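\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\KK}{\mathbb{K}}

\title{Homogeneous Formulas of Polynomial Size for\\ Elementary Symmetric Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in characteristic zero the elementary symmetric polynomials have homogeneous formulas of polynomial size. This answers a question of Hrube\v{s} and Yehudayoff. It follows that depth-three formulas can be homogenized at polynomial cost.
\end{abstract}

\section{Introduction}

Let $\KK$ be a field of characteristic zero. A \emph{formula} is a tree whose leaves are variables or constants and whose gates compute linear combinations or products. Its \emph{size} is the number of leaves, and it is \emph{homogeneous} if every gate computes a form. We study homogeneous formulas for
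\[
\sigma_{d,n}=\sum_{i_1<\dots<i_d}x_{i_1}\cdots x_{i_d}.
\]

The simplest homogeneous formulas are sums of powers of linear forms. Lee \cite{Lee} found the least number of summands for odd $d$, and the even case was settled in \cite{HJKKS}. This number is exponential for $\sigma_{d,2d}$. Nisan and Wigderson \cite{NW} had proved exponential lower bounds for elementary symmetric polynomials against all homogeneous formulas of depth three. In contrast, Ben-Or observed that interpolation gives an inhomogeneous formula of depth three and size $O(n^2)$; see \cite{SW}. For this reason $\sigma_{d,n}$ became the standard candidate for separating homogeneous from general formulas.

Nisan and Wigderson conjectured a lower bound $n^{\Omega(\log d)}$ for homogeneous formulas of any depth. Hrube\v{s} and Yehudayoff \cite{HY} refuted it for small $d$ by an upper bound $n\,d^{O(\log d)}$. For $n\ge 2d$ they also proved a lower bound $n\,d^{\Omega(\log d)}$ for formulas that are both homogeneous and multilinear. They asked whether $\sigma_{d,2d}$ has homogeneous formulas of polynomial size. The problem is taken up again in \cite[Section 5]{FLMST} and in \cite{FLST}, where superpolynomial lower bounds are proved for a weighted version of homogeneity. We know of no published improvement of the upper bound in \cite{HY}. We show that the answer is yes, in every degree.

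\begin{thm}\label{main}
There is an absolute constant $C$ such that, for all $d\le n$, the polynomial $\sigma_{d,n}$ has a homogeneous formula of size at most $n^C$ over $\KK$. More generally, for any power series $f_1,\dots,f_n$ in one variable with constant term $1$, the degree $d$ part of $f_1(x_1)\cdots f_n(x_n)$ has a homogeneous formula of size $(nd)^{O(1)}$.
\end{thm}

As in \cite{SW,HY}, we start from Newton's identities, which express $\sigma_{d,n}$ through the power sums $p_i=\sum_\nu x_\nu^i$. Write $[f]_D$ for the degree $D$ component of $f$. Ben-Or's interpolation gives a homogeneous formula for $[f]_D$ multiplied by a power of a new variable. A spare factor $p_a$ can pay for that power. As an example, let $F=p_a+p_{a+1}+p_{a+2}$, $2m\le a$ and $e=m(a+2)-D\in[0,2m]$. For suitable scalars $c_u$ we have
\[
p_a\,[F^m]_D=\sum_{\nu=1}^n\sum_{u=0}^{2m}c_u\,x_\nu^{a-e}\bigl(u^2x_\nu^2p_a+ux_\nu p_{a+1}+p_{a+2}\bigr)^m,
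\]
and the right side is a homogeneous formula. The proof reduces the general case to such pieces, using recursive calls whose degrees multiply to at most $d^{4/5}$. Apart from classical facts, it relies only on the depth reduction of \cite{FLMST}.

Section 2 introduces padded formulas and shows how spare factors pay for padding. Section 3 sets up the recursion by means of power sum decompositions of binary monomials. Section 4 treats powers of a polynomial whose degrees lie in one short interval, and Section 5 treats products over many intervals. Theorem \ref{main} and its consequence for depth-three formulas are proved in Section 6.

\section{Padded formulas}

Call $F=\sum_{\nu\le n}\sum_{i\ge1}c_{\nu,i}x_\nu^i$ \emph{diagonal}. Let $a(F)$ and $b(F)$ be the least and greatest degree occurring in $F$, and put $\ell(F)=b(F)-a(F)$. A \emph{part} of $F$ is the sum $F_J$ of its terms with degree in an interval $J$; zero parts are omitted. The \emph{drift} of a power $F^m$ is $m\,\ell(F)/a(F)$.

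Let $T(n,d)$ be the least size that suffices for homogeneous formulas for all $[\exp F]_D$, with $F$ diagonal in $n$ variables and $D\le d$. Taking logarithms shows that Theorem \ref{main} follows from a polynomial bound on $T(n,d)$.

From now on $d$ exceeds a large absolute constant, and
\[
W=d^{1/400},\qquad \eps=10^{-6},\qquad s_0=2^{\lceil\sqrt{\log d}\,\rceil},
\]
where $\log$ has base $2$. Note that $\log d=s_0^{o(1)}$ and $s_0=d^{o(1)}$. All implied constants are absolute, and all degrees and exponents are $d^{O(1)}$. A construction has \emph{polynomial cost} if it multiplies size by $(nd)^{O(1)}$.

We allow two kinds of leaves. A \emph{plain leaf} is a form in $x$. A \emph{pad} is a leaf $g\,t^j$, where $g$ is a form in $x$ and $t$ is a new variable; we call $j\ge 0$ its \emph{exponent}. The forms at the leaves, other than variables and constants, are called \emph{blocks}. A block counts as one leaf until we substitute a formula for it. A formula with no pads is \emph{plain}.

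A \emph{$(P,R)$-formula} for a form $h$ in $x$ is a homogeneous formula, with products of fan-in two, such that:
\begin{itemize}
\item it computes $ht^e$ for some $e$, and all its pads have exponent at most $R$;
\item every gate has a \emph{pad number}. This is $0$ at a plain leaf and $1$ at a pad, it adds at products, it is the same at a sum and at all its children, and it is $P$ at the root.
\end{itemize}
Thus $e\le PR$. The \emph{pad depth} is the largest number, along a path, of products in which both children have positive pad number. The formula is \emph{shallow} if its pad depth is $O(\log 2P)$. We say that a polynomial has formulas of a given kind if each of its components has one. In particular, a statement about $hU$, with $h$ a form, is a statement about each $h[U]_D$.

The following operations will be used without comment. Each multiplies size by $d^{O(1)}$, and each preserves shallowness when long products are arranged as balanced trees.
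\begin{itemize}
\item \emph{Interpolation.} If a formula computes $\sum_j g_jv^j$, then any one term $g_jv^j$ is a linear combination of copies of the formula with $v$ rescaled. For instance, the \emph{homogenization} $\sum_D[g]_Dt^{b-D}$ of a polynomial $g$ to degree $b$ is a sum of pads, and each component of $g$ can be recovered from it up to a power of $t$.
\item \emph{Splitting.} For $c,R\ge1$, a pad of exponent at most $cR$ is a product of $O(c)$ pads of exponent at most $R$. We may also increase $P$ by inserting factors $t^0$, so $P$ need only be specified by an upper bound.
\item \emph{Sums and products.} With $P$ more pads we can make $e=P\lfloor R\rfloor$. Hence a linear combination of $d^{O(1)}$ forms of equal degree with $(P,R)$-formulas has a $(2P,R)$-formula. Consequently a product of $O(1)$ polynomials with $(P,R)$-formulas has $(O(P),R)$-formulas, and their sizes add up to a factor $d^{O(1)}$.
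\end{itemize}

\begin{lemma}\label{pay}
Let $F$ be diagonal. If $hy^e$ has a homogeneous formula and $e\le a(F)$, then the variable $y$ can be removed at polynomial cost after multiplying $h$ by any component of $F$. If $F^m$ has drift at most $1$, then it has homogeneous formulas of size $(nd)^{O(1)}$ with no blocks.
\end{lemma}
\begin{proof}
We have $h[F]_i=\sum_\nu c_{\nu,i}x_\nu^{i-e}\,(hy^e)|_{y=x_\nu}$. For the second claim, homogenize $F$ with $y$ to degree $b(F)$, raise it to the power $m-1$, and interpolate. This gives $[F^{m-1}]_D\,y^e$ with $e\le m\ell(F)\le a(F)$, and the first claim applies.
\end{proof}

The next lemma replaces large pads by spare factors of the polynomial being computed.

\begin{lemma}\label{exchange}
Let $U,V$ be polynomials in $x$ with degrees in $[b-\ell,b]$ and $[b'-\ell,b']$, where $\gamma=b-b'>0$. The case $V=1$, $b'=0$ is allowed. Let $M$ and $g_1\ge\dots\ge g_c$ be positive integers with $c=O(1)$, $R\le Mg_1\gamma$ and $g_i\le Mg_{i+1}$. Put $r=PM\sum_i g_i$. From a $(P,R)$-formula for $h$ we obtain, at polynomial cost and for every $D$, a homogeneous formula for
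\[
h\,[(UV)^r]_D\;t^ey^{e'},\qquad e\le Pg_c\gamma,\quad e'\le 2r\ell.
\]
It has $2P$ pads in $t$, of exponent less than $g_c\gamma$, and $O(PM)$ pads in $y$, of exponent at most $g_1\ell$. The new blocks lie in the pads in $y$ and are components of $U^{g_i}$ and $V^{g_i}$. The pad depth grows by $O(\log 2PM)$, and by $O(\log 2P)$ if only the pads in $t$ are counted.
\end{lemma}
\begin{proof}
Let the given formula compute $ht^{e_0}$. Write the exponent of each pad as $j=j'+\sum u_ig_i\gamma$, with $0\le u_i\le M$ and $0\le j'<g_c\gamma$. Take new variables $v_i,w_i$ of degrees $g_ib,g_ib'$, and replace $t^j$ by
\[
t^{j'}\prod_i v_i^{u_i}w_i^{M-u_i}.
\]
Every pad gains the same degree. The children of a sum have equal pad numbers, so the formula stays homogeneous. It computes a polynomial
\[
\sum_{\alpha,\beta}h_{\alpha,\beta}\,t^\beta\prod_i v_i^{\alpha_i}w_i^{PM-\alpha_i},\qquad \beta\le e:=P(g_c\gamma-1).
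\]
Setting $v_i=t^{g_i\gamma}$ and $w_i=1$ shows that $h$ is the sum of those $h_{\alpha,\beta}$ with $\beta+\sum\alpha_ig_i\gamma=e_0$. Each of these has the same degree as $h$. Extract each such term by interpolation, multiply it by $t^{e-\beta}\prod v_i^{PM-\alpha_i}w_i^{\alpha_i}$, and add. The result is $ht^e\prod(v_iw_i)^{PM}$. Now substitute for $v_i,w_i$ the homogenizations in $y$ of $U^{g_i},V^{g_i}$, and interpolate in $y$.
\end{proof}

\begin{lemma}\label{chain}
Let $F$ be diagonal, and let $F'$ be diagonal or $1$, with $b(1)=\ell(1)=0$. Let $\ell\ge\ell(F),\ell(F')$ and $\gamma=b(F)-b(F')>0$. Suppose that $h$ has a $(P,R)$-formula with $R\ge\gamma$, and that $\mu\ge s_0$ satisfies
\begin{equation}\label{mu}
PR\,\ell\le\mu\gamma\,a(F),\qquad \mu^\eps\ell\le\gamma.
\end{equation}
Then for some $r,r'=O(PR/\gamma)$ the polynomial $hF^rF'^{\,r'}$ has $(O(\mu^\eps P),\gamma)$-formulas, at polynomial cost. Shallowness is preserved. The new blocks lie in pads and are components of $F^g$ and $F'^{\,g}$ with $g\le\lceil R/\gamma\rceil$.
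\end{lemma}
\begin{proof}
Put $M_0=\lceil\mu^{\eps^2/4}\rceil$ and $c=\lceil4/\eps\rceil$. As long as $R>\gamma$ and $4PR\ell>\gamma a(F)$, apply Lemma \ref{exchange} with
\[
U=F,\quad V=F',\quad M=\min(M_0,\lceil R/\gamma\rceil),\quad g_i=\lceil R/(M^i\gamma)\rceil,
\]
and set $y=t$. If $M=\lceil R/\gamma\rceil$, then all $g_i$ equal $1$ and all exponents are now at most $\gamma$. Otherwise $M^c\ge\mu^\eps$, so that $g_c\gamma\le\gamma+R\mu^{-\eps}$ and $g_1\ell\le R\ell/\gamma\le R\mu^{-\eps}$. Thus one step uses a power $(FF')^{O(PR/\gamma)}$ and replaces $(P,R)$ by
\[
\bigl(O(M_0P),\ \max(\gamma,R\mu^{-\eps})\bigr).
\]
Unless the new $R$ is $\gamma$, the product $PR$ has dropped by a factor of at least $\mu^{\eps/2}$. By \eqref{mu} we stop after at most $2/\eps+1$ steps, and $P$ has then grown by a factor $O(\mu^\eps)$.

If $R=\gamma$ we are done. Otherwise $4PR\ell\le\gamma a(F)$. Apply Lemma \ref{exchange} once more, with $c=g_1=1$ and $M=\lceil R/\gamma\rceil$. Then $e'\le a(F)$, so Lemma \ref{pay} removes $y$ using one more factor $F$. The blocks of this last step are components of $F$ and $F'$, and we write them out.
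\end{proof}

The exponents $r,r'$ depend only on the numerical data, not on $h$. We can therefore \emph{set aside} the required factors before building the formula to which the lemma is applied. The same holds for all later lemmas of this kind.

\begin{lemma}\label{small}
Let $F$ be diagonal. If $h$ has a shallow $(P,2a(F))$-formula with $P\le s_0^{O(1)}$, then $hF$ has plain formulas with the same blocks, at polynomial cost.
\end{lemma}
\begin{proof}
Let the formula compute $ht^e$, and put $q=\lceil a(F)/P\rceil$. In each pad replace $t^j$ by $t^{j'}w^u$, where $j=uq+j'$, $0\le j'<q$ and $\deg w=q$. Every gate then has degree at most $2P^2$ in $w$. Compute its coefficients in $w$ by separate formulas. The size increases only at products with two padded children, each time by a factor at most $2P^2+1$. The total factor is $P^{O(\log 2P)}=d^{O(1)}$.

The form $h$ is the sum of the coefficients of $w^\alpha t^\beta$ with $q\alpha+\beta=e$, and $\beta\le P(q-1)\le a(F)$. Interpolation in $t$ therefore gives a homogeneous formula for $ht^{a(F)}$. Apply Lemma \ref{pay}.
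\end{proof}

\section{Power sum decompositions}

We use the following depth reduction, due to Fournier, Limaye, Malod, Srinivasan and Tavenas.

\begin{thm}[{\cite[Sections 3.2 and 3.3]{FLMST}}]\label{depth}
A form of degree $H\ge2$ with a homogeneous formula of size $S$ also has a homogeneous formula of size at most $S^{1.01}$ and depth $O(\log H)$ in which every product has fan-in two.
\end{thm}

Put $\tau(H)=T(d^4,\lfloor H\rfloor)^{1.01}$. This will be the cost of a recursive call in degree $H$.

\begin{lemma}\label{root}
Let $Q\ge10$ and $L$ be integers, and let $F$ be diagonal with $a(F)\ge(1-1/Q)b(F)$ and $L\ge Qb(F)$. Suppose that $rb(F)>QL$, and put $q=\lceil r/\lfloor L/b(F)\rfloor\rceil$. Then $F^r$ is a linear combination of $q+1$ powers $(F^g+uF^{g'})^q$, $u\in\KK$, where all degrees of $F^g$ and $F^{g'}$ lie in $[(1-4/Q)L,\,L]$.
\end{lemma}
\begin{proof}
Let $g_0=\lfloor L/b(F)\rfloor\ge Q$, $g=\lfloor r/q\rfloor$ and $g'=\lceil r/q\rceil$. Since $q>Q$, we have $(1-2/Q)g_0\le g\le g'\le g_0$. Together with $(1-1/Q)L\le g_0b(F)\le L$, this gives the bounds on the degrees. Now $F^r=(F^g)^{q-k}(F^{g'})^k$ for some $0\le k\le q$. By interpolation in $u$, a monomial $X^{q-k}Y^k$ is a linear combination of $q+1$ powers $(X+uY)^q$.
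\end{proof}

\begin{lemma}\label{product}
Let $Q\ge10$ and $B\le d$ be positive integers, $H=BQ^2$ and $D\le2d$. Consider at most $B$ diagonal polynomials $F_J$ with
\[
a(F_J)\ge(1-1/Q)b(F_J),\qquad b(F_J)\le D/(HQ),
\]
and power series $f_J(u)$ with constant term $1$. Then the components of degree at most $D$ of $\prod_Jf_J(F_J)$ have shallow $(O(H),D/(HQ))$-formulas of size $d^{O(1)}\tau(2H)$. The blocks lie in pads and are components of powers $F_J^g$ with $gb(F_J)\le D/H$.
\end{lemma}
\begin{proof}
Put $L=\lfloor D/H\rfloor$, and let $A_J$ be the truncation of $f_J$ after degree $k_J=\lfloor QL/b(F_J)\rfloor$. Then
\[
\prod_Jf_J(F_J)=\prod_JA_J(F_J)\cdot\exp\Bigl(\sum_J\sum_{r>k_J}c_{J,r}F_J^r\Bigr)
\]
for some scalars $c_{J,r}$. We treat the two factors separately.

A power $F_J^r$ with $r\le k_J$ is a product of $2Q$ powers $F_J^g$ with $0\le g\le L/b(F_J)$. Homogenize each of them to degree $L$, and split each pad into $O(Q)$ pads of exponent at most $D/(HQ)$. Then $A_J(F_J)$ uses $O(Q^2)$ pads, and the first factor uses $O(H)$.

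In the second factor we may assume $r\le D$. By Lemma \ref{root}, the argument of $\exp$ is a diagonal polynomial in at most $d^4$ expressions $Z=F_J^g+uF_J^{g'}$. Regard these as variables, and let $E_j$ be the component of degree $j$ of the exponential. Each $Z$ has its degrees in $[(1-4/Q)L,L]$, so only $j\le2H$ matters. By Theorem \ref{depth}, $E_j$ has a homogeneous formula of size $\tau(2H)$ and depth $O(\log H)$ with products of fan-in two. Substitute for each $Z$ its homogenization to degree $L$, whose pads have exponent at most $4L/Q$. Then split the pads, interpolate, and sum over $j$.
\end{proof}

\section{Narrow polynomials}

A diagonal polynomial $F$ is \emph{narrow} if $\ell(F)\le a(F)/W$. Throughout this section $F$ is narrow, $a=a(F)$, and $mb(F)\le2d$. Parts of $F$ are again narrow. If $m\le W$, then $F^m$ has drift at most $1$.

The next lemma is the source of the saving in the recursion. It divides the drift by $\omega$, but its recursive call has degree only $\omega^{3/4}$.

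\begin{lemma}\label{gain}
Suppose that $F^m$ has drift at most $\phi$, that $s_0\le\omega\le W^{1/2}$, and that $\phi^\eps\le\omega^{0.01}$. Then $F^m$ has shallow $(\omega^{0.9},b(F))$-formulas of size $(nd)^{O(1)}\tau(\omega^{3/4})$. The blocks are components of powers of parts of $F$, with exponent at most $m$ and drift at most $\phi/\omega$.
\end{lemma}
\begin{proof}
If $m<2\omega$, use Lemma \ref{pay}. Otherwise put $B=\lceil\omega^{1/3}\rceil$, $Q=\lceil\omega^{1/5}\rceil$ and $H=BQ^2$. Then
\[
2H\le\omega^{3/4},\qquad HQ\le\omega,\qquad HB\ge2\omega.
\]
Cut $F$ into at most $B$ parts with $\ell(F_J)\le\ell(F)/B$. Apply Lemma \ref{product} to $\exp(uF)=\prod_J\exp(uF_J)$ with $D=mb(F)$, and interpolate in $u$. After splitting the pads, every power $F^{m'}$ with $m'\le m$ has $(P,R)$-formulas with
\[
P=O(\omega/Q),\qquad R=mb(F)/(2\omega).
\]
Their blocks come from powers $F_J^g$ with $g\le2m/H$, which have drift at most $2\phi/(HB)\le\phi/\omega$.

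Now apply Lemma \ref{chain} with $F'=1$ and $\mu=\max(\phi,s_0)$. Condition \eqref{mu} holds because $PR\le mb(F)$ and $F$ is narrow. The lemma needs a factor $F^r$ with $r=O(m/Q)\le m$, so we take $m'=m-r$. Its new blocks come from powers $F^g$ with $g\le m/\omega$. The final pad number is $O(\mu^\eps\omega^{4/5})\le\omega^{0.9}$.
\end{proof}

To remove the remaining pads we need two spare powers whose degrees differ by a small nonzero amount. We find them by sorting the terms of $F^m$ according to how widely their factors are spread around the median degree.

\begin{lemma}\label{structure}
Let $m\ge W$. Then $F^m$ is a linear combination of $d^{O(1)}$ products $Y\Gamma^2$. Each has a parameter $s$ with $s_0\le s\le d$ and the following properties, in which $G_0,G_1,G_2$ and the $F_j$ are parts of $F$.
\begin{enumerate}
\item $\Gamma=G_0^{\lfloor m/30\rfloor}(G_1G_2)^k$, and $G_0^m$ has drift at most $s^{1+\eps}$.
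\item If $s=s_0$, then $k=0$. If $s>s_0$, then $\gamma=b(G_1)-b(G_2)$ satisfies
\[
s^\eps\max(\ell(G_1),\ell(G_2))\le\gamma\le a/W,\qquad k\gamma\ge a\,s^{1-4\eps}.
\]
\item $Y$ is a product of $O(1)$ powers of parts of $F$ and of $O(s^\eps)$ polynomials $f_j(F_j)$, where $\sum_j\deg f_j=O(ms^{-\eps})$.
\item Every power occurring in $Y$, in an $f_j(F_j)$, or in $\Gamma^2$ has exponent at most $m$ and drift $O(s^{1+\eps})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $F^m=m!\sum\prod_i[F]_i^{m_i}/m_i!$, the sum being over vectors $(m_i)$ with total $m$. The \emph{count} of a set $J$ of degrees is $\sum_{i\in J}m_i$. Suppose that the degrees are partitioned into intervals and that each count is restricted separately. Then the sum over the allowed vectors has the form $\prod_Jf_J(F_J)$, where $f_J$ is a monomial if the count of $J$ is fixed. We can also fix the total counts of $O(1)$ unions of these intervals by interpolation, which only rescales the arguments of the $f_J$.

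Let $i_0$ be the least degree such that the degrees up to $i_0$ have count at least $m/2$. Each side of $i_0$, with $i_0$ included, has count at least $m/2$. Measure distance by $\xi(i)=|i-i_0|\,m/a\le m/W$. A \emph{shell of radius $2^j$} consists of the degrees on one side of $i_0$ with $2^{j-1}<\xi\le2^j$. Let $s\ge s_0$ be the least power of two such that
\begin{equation}\label{shell}
\text{every shell of radius }2^j>s^{1+\eps}\text{ has count at most }sm/2^j.
\end{equation}
The condition is monotone in $s$, and $s\le d$. If $s>s_0$, some shell violates \eqref{shell} for $s/2$. Call the first such shell, in a fixed order, the \emph{witness}. Given $i_0$, prescribing $s$ and the witness restricts each shell separately, and restricts only shells of radius greater than $(s/2)^{1+\eps}$.

We single out $O(1)$ \emph{pieces}: the degree $i_0$, the witness, the at most two shells on each side with radius in $((s/2)^{1+\eps},s^{1+\eps}]$, and on each side the union of all smaller shells. The other shells are \emph{far}. There are $O(\log d)$ far shells, and the bounds in \eqref{shell} for them add up to at most $4ms^{-\eps}$. Fix $i_0$, $s$, the witness, the count of each piece, and the total count of the far shells on each side. These data also determine the median condition. We obtain $d^{O(1)}$ products, in which each piece gives a power and each far shell gives a factor $f_j(F_j)$. All drifts are at most $s^{1+\eps}$.

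Consider the side opposite to the witness, or either side if $s=s_0$. With $i_0$ included it has at most four pieces, so one of them has count at least $m/10$. Let $G_0$ be the corresponding part. It lies within distance $s^{1+\eps}$ of $i_0$, which gives the drift bound in (1). If $s=s_0$ we are done.

Otherwise let $G$ be the part given by the witness, and let $2z$ be its radius. Then $s^{1+\eps}/8<z\le m/W$, and the count of the witness exceeds $sm/(4z)$. The degrees of $G$ differ from those of $G_0$ by more than $za/m$, while $\ell(G),\ell(G_0)\le8za/m$. Cut each of $G$ and $G_0$ into at most $K=\lceil8s^\eps\rceil$ parts with $\ell\le s^{-\eps}za/m$. Put $k=\lfloor ms^{1-3\eps}/z\rfloor$. Then
\[
2kK=O(ms^{1-2\eps}/z)=O(ms^{-3\eps}),
\]
so we can split off $G^{2kK}$ and $G_0^{2kK}$ and still keep $G_0^{2\lfloor m/30\rfloor}$.

In every term of $G^{2kK}$ some part has count at least $2k$. Sort the terms by the first such part. This writes $G^{2kK}$ as a linear combination of $d^{O(1)}$ products, each consisting of the $2k$-th power of one part and at most $K$ factors $f_j(F_j)$ with $\deg f_j\le2kK$. Do the same for $G_0^{2kK}$. Name the two selected parts $G_1,G_2$ so that $b(G_1)>b(G_2)$. Then $za/m<\gamma\le\ell(F)$, and (2)--(4) follow.
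\end{proof}

\begin{lemma}\label{pair}
In the situation of Lemma \ref{structure}, let $s>s_0$. If $h$ has a $(P,2a)$-formula with $P\le\min(s,W)^{0.95}$, then $hG_1^{r_1}G_2^{r_2}$ has plain formulas with the same blocks for some $r_1,r_2\le k$, at polynomial cost.
\end{lemma}
\begin{proof}
Apply Lemma \ref{chain} to $G_1,G_2$ with $\ell=\gamma s^{-\eps}$ and $\mu=s$. It uses exponents $O(Pa/\gamma)=o(k)$. Its new blocks come from powers of drift at most $\lceil2a/\gamma\rceil\gamma s^{-\eps}/a\le1$, so Lemma \ref{pay} computes them. The remaining power of $t$ has exponent $O(s^\eps P\gamma)=O(d^\eps W^{-0.05}a)\le a$. Remove it by Lemma \ref{pay}, using one more factor $G_1$.
\end{proof}

\begin{prop}\label{narrow}
The power $F^m$ has homogeneous formulas, with no blocks, of size
\[
(nd)^{O(1)}\,\tau(W^{3/8})^{800}.
\]
The same holds for each product $Y\Gamma$ from Lemma \ref{structure}.
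\end{prop}
\begin{proof}
We show by induction on $j\le800$ that size $(nd)^{O(1)}\tau(W^{3/8})^j$ suffices for $F^m$ when its drift is at most $W^{j/2}$. Every drift is at most $d=W^{400}$. The case $j=0$ is Lemma \ref{pay}, so let $j\ge1$ and $m\ge W$. Take one product $Y\Gamma^2$ or $Y\Gamma$, with parameter $s$. Set aside from one copy of $\Gamma$ the factors required below, and call the rest $Y'$.

Represent a component of each of the $O(1)$ powers in $Y'$ by a single pad of exponent $0$. Homogenize each $f_i(F_i)$ to degree $2a\deg f_i$, and split its pads to exponent at most $R=mas^{-2\eps}$. By (3), this gives shallow $(P,R)$-formulas for $Y'$ of size $d^{O(1)}$, with $P=O(s^\eps)$.

Apply Lemma \ref{chain} to $G_0$ with $F'=1$ and $\mu=s^2$. Condition \eqref{mu} follows from (1) and narrowness, and the lemma uses $O(ms^{-\eps})$ factors $G_0$. We obtain shallow $(O(s^{3\eps}),2a)$-formulas. All their blocks lie in pads, and come from powers of drift at most
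\[
\phi=\min(W^{j/2},s^{1+2\eps}).
\]

Put $\omega=\min(W^{1/2},s^{1+2\eps})$. Both $\phi^\eps$ and $s^{3\eps}$ are at most $\omega^{0.01}$, so Lemma \ref{gain} applies to every block. Arrange that the resulting formulas have a common pad number and a common extra factor $t^{e_0}$, and substitute them into the pads. A pad without a block is also multiplied by $t^{e_0}$. Every pad gains the same degree, so homogeneity is preserved. We obtain shallow $(\omega^{0.92},2a)$-formulas of size $(nd)^{O(1)}\tau(W^{3/8})$.

Remove the pads by Lemma \ref{pair} if $s>s_0$, and by Lemma \ref{small}, with one factor $G_0$, if $s=s_0$. The remaining blocks come from powers of drift at most $\phi/\omega\le W^{(j-1)/2}$, and the induction hypothesis applies to them.
\end{proof}

\section{Many intervals}

In this section $F$ is diagonal with degrees in $[a,\rho a]$, where $\rho\le W^{1/5}$, and $\eta$ is $W^{-1}$ or $W^{-4}$. Let $F_J$ be the part of $F$ with degrees in $[(1+\eta)^J,(1+\eta)^{J+1})$, and put $b_J=b(F_J)$. There are $O(\eta^{-1}\log d)$ such parts, and they are narrow. Call $J$ and $J'$ \emph{$\kappa$-close} if there are integers $1\le u,v\le\kappa$ with
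\[
|\ln(b_J/b_{J'})-\ln(u/v)|\le\kappa^2\eta.
\]
A given index is $\kappa$-close to $O(\kappa^4)$ indices. Two parts that are not close can be used to remove pads.

\begin{lemma}\label{layers}
Let $\kappa$ be an integer with $s_0\le\kappa\le W^{1/100}$. Let $F_0,F_1$ be two of these parts, whose indices are not $\kappa$-close, labelled so that $b_0\ge b_1$. Suppose that $h$ has a shallow $(P,Nb_0)$-formula with $1\le P,N\le\kappa^{1500}$. Then for some $r=O(PN/\eta)$ the polynomial $h(F_0F_1)^r$ has plain formulas, at polynomial cost. The new blocks are components of powers of $F_0$ and $F_1$.
\end{lemma}
\begin{proof}
We first treat a formula with few pads.

\emph{Claim.} A $(P_1,b_0)$-formula with $P_1\le\kappa^{1/2}$ can be made plain, at polynomial cost, using at most $1/\eta$ factors $F_0$ and at most $1/\eta$ factors $F_1$.

Dirichlet's theorem gives $1\le v\le\kappa$ and $0\le u\le\kappa$ such that $\gamma=|vb_1-ub_0|\le b_0/\kappa$. We also have $\gamma\ge\kappa^2\eta b_0/2$. For $u\ge1$ this follows from non-closeness, and for $u=0$ it follows from $b_1\ge b_0/\rho$. Apply Lemma \ref{exchange} with
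\[
\{U,V\}=\{F_1^v,F_0^u\},\quad \ell=\kappa\eta b_0,\quad c=g_1=1,\quad M=\lceil b_0/\gamma\rceil\le4/(\kappa^2\eta).
\]
Then $e+e'\le9P_1b_0/\kappa\le a(F_0)$. Set $y=t$ and apply Lemma \ref{pay} with $F_0$. At most $\kappa P_1M+1\le1/\eta$ factors of each kind are used. This proves the claim.

We now cut the given formula into layers. Put $\Delta=\lfloor(\log\kappa)/3\rfloor$ and $k=\lceil4N/\eta\rceil$. A pad has \emph{level} $0$. Any other gate with positive pad number has level $1+\lfloor\delta/\Delta\rfloor$, where $\delta$ is the pad depth of its subformula. By shallowness the root has level $O(1)$. Let $\bar g$ denote the value of a gate $g$ at $t=1$. We prove by induction on $i$ that if $g$ has pad number $p\ge1$ and level at most $i$, then
\[
\bar g\,(F_0F_1)^{ikp}
\]
has plain formulas, at polynomial cost. At the root this is the lemma. For $i=0$ it is clear, and in the induction step we may assume that $g$ has level exactly $i$.

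Consider the maximal subformulas $g'$ of $g$ with pad number $p'\ge1$ and level less than $i$. Replace each by the homogenization of $\overline{g'}(F_0F_1)^{(i-1)kp'}$ to degree
\[
\deg g'+(i-1)kp'(b_0+b_1).
\]
Here each component is computed by its plain formula and multiplied by one pad $t^j$, where $j\le p'Nb_0+2ikp'\eta b_0=O(pNb_0)$. Every remaining gate gains a degree proportional to its old pad number, so the formula stays homogeneous. At $t=1$ it computes $\bar g(F_0F_1)^{(i-1)kp}$.

A path from $g$ to a new pad meets at most $\Delta$ products with two padded children. After inserting factors $t^0$ below the sum gates and interpolating, we thus have $(2^\Delta,O(pNb_0))$-formulas. Apply Lemma \ref{chain} to $F_0$ with $F'=1$ and $\mu=\kappa^{4000}$. It uses $O(2^\Delta pN)\le kp/2$ factors $F_0$, and leaves $O(\mu^\eps2^\Delta)\le\kappa^{1/2}$ pads of exponent at most $b_0$. The claim removes them, using at most $1/\eta\le kp/2$ factors of each kind. The unused factors of $(F_0F_1)^{kp}$ enter as blocks. The subformulas $g'$ are disjoint, so each of the $O(1)$ levels multiplies the total size by $(nd)^{O(1)}$.
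\end{proof}

From now on, $\Theta$ denotes a bound of the form $(nd)^{O(1)}\tau(W^{14})\,\tau(W^{3/8})^{800}$.

\begin{prop}\label{heavy}
There is an absolute constant $\lambda\ge10$ with the following property. Let each $f_J(u)$ be a power series of the form $1+(\text{terms of degree at least }W^{25})$, and let $D\le d$. Let $X$ be narrow with degrees in $[a,\rho a]$, and suppose that $ma(X)\ge\lambda\eta D$ and $mb(X)\le2d$. Then
\[
X^m\Bigl[\prod_Jf_J(F_J)\Bigr]_D
\]
has homogeneous formulas of size $\Theta$ with no blocks.
\end{prop}
\begin{proof}
We may assume $D\ge W^{25}a$, since otherwise the component is constant or zero. Expand the product into terms $\prod F_J^{r_J}$. Call $J$ \emph{active} if $r_J>0$, in which case $r_J\ge W^{25}$. Only terms with $r_Jb_J\le2d$ for all $J$ matter. Terms with a single active index are covered by Proposition \ref{narrow}.

In any other term, let $J_0$ be the first index that maximizes $r_Jb_J$. Put $\Lambda_*=\lfloor W^{1/100}\rfloor$. The \emph{score} of $J$ is the least $\kappa$ such that $J$ and $J_0$ are $\kappa$-close, capped at $\Lambda_*$. Among the active indices other than $J_0$, let $J_1$ be the first of maximal score, and call that score $\Lambda$. If $\Lambda\ge2$, then $J_0$ and $J_1$ are not $(\Lambda-1)$-close.

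Fixing $J_0,J_1$ and their exponents $r_0,r_1$ imposes a separate condition on each other $r_J$, and the value $0$ is always allowed. Hence it suffices to treat $d^{O(1)}$ products
\[
F_{J_0}^{r_0}F_{J_1}^{r_1}\,\Pi,\qquad \Pi=\prod_{J\text{ of score}\,\le\Lambda}\tilde f_J(F_J),
\]
where $\tilde f_J(0)=1$ and $\tilde f_J(F_J)$ has degree at most $r_0b_{J_0}$. We must compute a component of $\Pi$ of degree at most $D$, times arbitrary components of $F_{J_0}^{r_0}$, $F_{J_1}^{r_1}$ and $X^m$. In each case below we construct plain formulas of size $(nd)^{O(1)}\tau(W^{14})$. Their blocks, including all unused factors, are covered by Proposition \ref{narrow}.

\emph{Case 1: $\Lambda=\Lambda_*$.} Apply Lemma \ref{product} to $\Pi$ with $B=O(\eta^{-1}\log d)$ and $Q=\lfloor1/\eta\rfloor$. Here $H\le W^{13}$ and $D/(HQ)\ge\rho a$. We get shallow $(P,R)$-formulas with $P=O(H)$, $R\ge\rho a$ and $PR=O(\eta D)$.

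Apply Lemma \ref{chain} to $X$ with $F'=1$ and $\mu=d$. If $\lambda$ is large enough, then \eqref{mu} holds and $X^m$ supplies the required factors. We now have shallow $(W^{14},\rho a)$-formulas. Lemma \ref{layers}, with $\kappa=\Lambda_*-1$ and $N=\rho$, removes the pads. It uses at most $W^{19}$ factors of each of $F_{J_0}$ and $F_{J_1}$.

\emph{Case 2: $\Lambda<\Lambda_*$.} Now $\Pi$ has at most $B=O(\Lambda^4)$ factors. Apply Lemma \ref{product} with $Q=\lceil\lambda\rceil B\le W$ and with the degree bound $\min(d,Br_0b_{J_0})$, which is at least $W^{25}a$. We get shallow $(P,R)$-formulas with $P=O(\Lambda^{12})$, $R\ge\rho a$ and $PR\le Cr_0b_{J_0}/\lambda$, where $C$ does not depend on $\lambda$.

Decompose $F_{J_0}^{\lfloor r_0/2\rfloor}$ by Lemma \ref{structure}, and consider one product $Y\Gamma^2$, with parameter $s$. The components of $Y\Gamma$ will be blocks, and the other copy of $\Gamma$ supplies spare factors. Apply Lemma \ref{chain} to $G_0$ with $F'=1$ and $\mu=s^2$. If $\lambda$ is large enough, then \eqref{mu} follows from Lemma \ref{structure}(1), and at most half of the factors $G_0$ in $\Gamma$ are used. We now have shallow $(P',b_{J_0})$-formulas with $P'=O(\Lambda^{12}s^{2\eps})$. There are three possibilities.
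\begin{itemize}
\item If $s>\max(s_0,\Lambda^{24})$, then $P'\le\min(s,W)^{0.95}$, and Lemma \ref{pair} removes the pads.
\item If $s\le\max(s_0,\Lambda^{24})$ and $\Lambda\le s_0$, then $P'\le s_0^{O(1)}$, and Lemma \ref{small} removes them with one factor $F_{J_0}$.
\item If $s\le\Lambda^{24}$ and $\Lambda>s_0$, then $P'\le\Lambda^{13}$. Lemma \ref{layers}, with $\kappa=\Lambda-1$ and $N=1$, removes them with at most $W^5$ factors of each of $F_{J_0}$ and $F_{J_1}$.
\end{itemize}
In the last two possibilities, the factors $F_{J_0}$ come from the half of $F_{J_0}^{r_0}$ that was not decomposed.
\end{proof}

\section{An upper bound}

Fix $\lambda$ as in Proposition \ref{heavy}, and put $\rho=W^{1/(20\lambda)}$. We first separate, in $\exp F$, the intervals that are used many times from those that are used few times.

\begin{lemma}\label{class}
Let $F$ be diagonal with degrees in $[a,\rho a]$, where $\rho a\le d/W^{40}$. Each component of $\exp F$ of degree at most $d$ is a sum of $d^{O(1)}$ products
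\[
g\,[\exp F']_{D'}\,[\exp F'']_{D''}.
\]
Here $F',F''$ are parts of $F$ or zero, $D',D''\le d/W$, and $g$ has a homogeneous formula of size $\Theta$.
\end{lemma}
\begin{proof}
We may assume that the degree exceeds $d/W$. Cut $F$ as in Section 5 with $\eta=1/W$, and number the parts $F_1,\dots,F_N$ in increasing order. Then $N\le2W\ln\rho+2$. Put $w_J=(1+4\lambda/W)^Jd/W^3$. By the choice of $\rho$,
\begin{equation}\label{thresholds}
\frac{\lambda}{W}\sum_{J'<J}w_{J'}\le\frac{w_J}{4},\qquad \sum_Jw_J\le\frac dW.
\end{equation}
Let $k_J=\lceil w_J/b_J\rceil\ge W^{37}$ and $A_J(u)=\sum_{r<k_J}u^r/r!$, so that $A_J(F_J)$ has degree less than $w_J$. Sorting the terms by the first $J$ whose exponent reaches $k_J$ gives
\[
\exp F=\prod_JA_J(F_J)+\sum_J\sum_{r\ge k_J}\frac{F_J^r}{r!}\,\Pi_J\exp(F_{>J}),\qquad \Pi_J=\prod_{J'<J}A_{J'}(F_{J'}).
\]
By \eqref{thresholds} the first term does not contribute. Fix $J$ and $r$ with $ra(F_J)\le d$. Split $F_J^r$ into three powers $F_J^m$, each with $ma(F_J)\ge w_J/4$.

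The series $A_{J'}(u)e^{-u}$ is $1$ modulo $u^{k_{J'}}$, and
\[
\Pi_J=\exp(F_{<J})\cdot\prod_{J'<J}\bigl(A_{J'}e^{-u}\bigr)(F_{J'}).
\]
The left side is a polynomial of degree at most $\sum_{J'<J}w_{J'}$. Its components therefore involve only components of at most this degree of the two factors on the right. By \eqref{thresholds}, Proposition \ref{heavy} applies to such a component of the second factor, multiplied by one of the three powers $F_J^m$.

Next cut $F_{>J}$ into parts $F_I$ with $\eta=W^{-4}$. Put $A(u)=\sum_{r<W^{25}}u^r/r!$ and $\Pi'=\prod_IA(F_I)$. The degree of $\Pi'$ is $O(W^{29}\rho a\log d)\le d/W$, and
\[
\exp(F_{>J})=\Pi'\cdot\prod_I(e^u/A)(F_I),\qquad
\Pi'=\exp(F_{>J})\cdot\prod_I(Ae^{-u})(F_I).
\]
In the second identity only components of degree at most $d/W$ are needed. Since $\lambda W^{-4}d\le w_J/4$, Proposition \ref{heavy} applies to each of the two products over $I$, multiplied by one of the two remaining powers $F_J^m$. The lemma follows with $F'=F_{<J}$ and $F''=F_{>J}$.
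\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\theta(d)=1-1/\log(2d)$. Let $S(n,d)$ be the least size with the following property: for every diagonal $F$ in $n$ variables and every $D\le d$, some $[\exp F]_D\,y^e$ with $e\le\theta(d)b(F)$ has a homogeneous formula of that size. Non-integer values of $d$ are rounded down. Terms of $F$ of degree greater than $d$ can be discarded. We have
\[
\exp F=1+\sum_i\sum_{r\ge1}\frac{[F]_i^r}{r!}\exp(F_{<i}),
\]
and by Lemma \ref{pay} one factor $[F]_i$ removes $y$ from the formula for a component of $\exp(F_{<i})$. Hence, for all $n$ and $d$,
\begin{equation}\label{TS}
T(n,d)\le n\,(2d)^{O(1)}S(n,d).
\end{equation}
We claim that for large $d$
\begin{equation}\label{rec}
S(n,d)\le d^{O(1)}\Bigl(S\bigl(n,d/\sqrt W\bigr)+S\bigl(2nd^2,\sqrt d\bigr)\Bigr)+(nd)^{O(1)}\tau(W^{14})\,\tau(W^{3/8})^{800}.
\end{equation}

Let $b=b(F)\le d$. If $b\le d/W^{40}$, put $F_{\rm low}=F$. Otherwise write $F=F_{\rm low}+F_{\rm top}$, where $F_{\rm top}$ consists of the terms of degree greater than $b/W^{40}$. In both cases $b(F_{\rm low})\le d/W^{40}$.

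Cut $F_{\rm low}$ into $O(1)$ parts whose degrees vary by a factor at most $\rho$, and apply Lemma \ref{class} to each. A component of $\exp F_{\rm low}$ becomes a sum of $d^{O(1)}$ terms $g\prod_i[\exp F_i]_{D_i}$. Here $g$ has a homogeneous formula of size $\Theta$, there are $O(1)$ factors, and $D^*=\sum D_i\le d/\sqrt W$. The product over $i$ is the coefficient of $\prod u_i^{D_i}$ in
\[
\Bigl[\exp\sum_iF_i(u_ix)\Bigr]_{D^*}.
\]
By interpolation in the scalars $u_i$, we can compute the components of $\exp F_{\rm low}$ times $y^e$, with $e\le\theta(d)b(F_{\rm low})$, in size $d^{O(1)}S(n,d/\sqrt W)+\Theta$. This settles the case $F=F_{\rm low}$.

In the other case $b>d/W^{40}$, and the exponent just used is at most $b/W^{40}$. Put $L=\lfloor d/W^{160}\rfloor$ and $Q=\lfloor W^{80}\rfloor$. Every term $x_\nu^i$ of $F_{\rm top}$ has $i>QL$, so Lemma \ref{root} applies to it, with $x_\nu$ in place of $F$. Thus $F_{\rm top}$ is a diagonal polynomial, of degree at most $\lceil b/L\rceil$, in at most $2nd^2$ expressions $Z=x_\nu^g+ux_\nu^{g'}$. Only components of degree $j\le2d/L\le\sqrt d$ in the $Z$'s matter.

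Compute these components in size $S(2nd^2,\sqrt d)$, using an auxiliary variable $y'$. Substitute $y'=y^L$, replace each $Z$ by its homogenization in $y$ to degree $L$, and interpolate in $y$. This computes the components of $\exp F_{\rm top}$ times a power of $y$ with exponent at most
\[
\theta(\sqrt d)(b+L)+8d/Q\le\bigl(\theta(\sqrt d)+O(W^{-40})\bigr)b.
\]
Since $\theta(d)-\theta(\sqrt d)=\Omega(1/\log d)$, the total exponent for $\exp F=\exp F_{\rm low}\cdot\exp F_{\rm top}$ is at most $\theta(d)b$. This proves \eqref{rec}.

Let $C_0\ge1$ be at least the exponent of $n$ in the last term of \eqref{rec}. We prove by induction on $d$, for all $n$ at once, that $S(n,d)\le n^{C_0}(2d)^A$ for a large constant $A$. Let $d_0$ be an absolute constant above which all the preceding estimates hold; it does not depend on $A$. For $d\le d_0$, expanding the exponential in the $[F]_i$ gives size $O(n)$, which suffices if $A$ is large.

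For $d>d_0$, the induction hypothesis and \eqref{TS} give $\tau(H)\le d^{O(1)}(2H)^{1.01A}$ for $H\le W^{14}$. Therefore
\[
\tau(W^{14})\,\tau(W^{3/8})^{800}\le d^{O(1)}\bigl(2^{801}W^{314}\bigr)^{1.01A}\le d^{O(1)}d^{0.9A},
\]
where the last step holds if $d_0$ was chosen large enough. By \eqref{rec},
\[
S(n,d)\le n^{C_0}(2d)^A\cdot d^{O(1)}\bigl(W^{-A/2}+d^{-A/2}+d^{-A/10}\bigr).
\]
The implied constant does not depend on $A$, so the induction closes for large $A$. By \eqref{TS}, $T(n,d)$ is polynomial in $n$ and $d$.

Finally, $\prod_\nu f_\nu(x_\nu)=\exp\sum_\nu\ln f_\nu(x_\nu)$, and the truncation of $\sum_\nu\ln f_\nu(x_\nu)$ after degree $d$ is diagonal. Taking $f_\nu(u)=1+u$ gives $\sigma_{d,n}$.
\end{proof}

The choice $f_\nu(u)=1/(1-u)$ gives the same bound $(nd)^{O(1)}$ for the complete homogeneous symmetric polynomials. The next statement was known to follow from a polynomial bound for $\sigma_{d,n}$ \cite[Section 5]{FLMST}.

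\begin{cor}
Over a field of characteristic zero, every component of a polynomial with a depth-three ($\Sigma\Pi\Sigma$) formula of size $s$ has a homogeneous formula of size $s^{O(1)}$.
\end{cor}
\begin{proof}
Up to a scalar, a product of affine forms is $L_1\cdots L_k\,(1+L'_1)\cdots(1+L'_m)$ with all $L_i,L'_j$ linear. Its component of degree $d$ is $L_1\cdots L_k\,\sigma_{d-k,m}(L'_1,\dots,L'_m)$. Apply Theorem \ref{main} to each product.
\end{proof}

\begin{rmk}
By Theorem \ref{main} and the lower bound of \cite{HY}, the polynomial $\sigma_{d,2d}$ has homogeneous formulas of polynomial size and multilinear formulas of polynomial size, but needs size $d^{\Omega(\log d)}$ when both properties are required.
\end{rmk}

\begin{rmk}
The exponent $C$ given by the proof is very large, and we have not tried to reduce it. The argument uses logarithms and exponentials, so it does not apply in small characteristic. It also does not decide whether formulas of arbitrary depth can be homogenized at polynomial cost.
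\end{rmk}

\begin{thebibliography}{9}

\bibitem{FLMST}
H.~Fournier, N.~Limaye, G.~Malod, S.~Srinivasan and S.~Tavenas, \emph{Towards optimal depth-reductions for algebraic formulas}, Proc. CCC 2023; arXiv:2302.06984.

\bibitem{FLST}
H.~Fournier, N.~Limaye, S.~Srinivasan and S.~Tavenas, \emph{On the power of homogeneous algebraic formulas}, Proc. STOC 2024; ECCC TR23-191.

\bibitem{HJKKS}
K.~Han, J.-H.~Ju, T.~Kim, Y.~Kim and S.~Sim, \emph{Ranks of monomials and elementary symmetric polynomials}, arXiv:2612.34894.

\bibitem{HY}
P.~Hrube\v{s} and A.~Yehudayoff, \emph{Homogeneous formulas and symmetric polynomials}, Comput. Complexity \textbf{20} (2011), 559--578.

\bibitem{Lee}
H.~Lee, \emph{Power sum decompositions of elementary symmetric polynomials}, Linear Algebra Appl. \textbf{492} (2016), 89--97.

\bibitem{NW}
N.~Nisan and A.~Wigderson, \emph{Lower bounds on arithmetic circuits via partial derivatives}, Comput. Complexity \textbf{6} (1996/97), 217--234.

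\bibitem{SW}
A.~Shpilka and A.~Wigderson, \emph{Depth-3 arithmetic circuits over fields of characteristic zero}, Comput. Complexity \textbf{10} (2001), 1--27.

\end{thebibliography}

\end{document}
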